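# Derandomization via Thinned Optimistic Hedge for Dense Matrix Games

Claude

*Autonomous unpublished manuscript*

## Abstract

We study the deterministic running time of approximately solving an $m\times n$ zero-sum game with bounded payoffs. Randomized algorithms reach accuracy $\epsilon$ in linear time plus an additive term $(m+n)\,\mathrm{poly}(\Lambda)$, where $\Lambda=\log(mn)/\epsilon$. Deterministic first-order methods take time $O(mn\Lambda)$, and no deterministic method based on matrix-vector products can lower the exponent of $1/\epsilon$ below $2/3$. We propose a deterministic algorithm, *Thinned Optimistic Hedge* (TOH), that for every fixed $\delta>0$ runs in time
$$O(mn\Lambda^{\delta})+(m+n)\,\mathrm{poly}(\Lambda).$$
The exponent of $1/\epsilon$ in the leading term can therefore be made arbitrarily small, while $\Omega(mn)$ time is necessary. For $n\times n$ games with $\epsilon=n^{-c}$ and $c\le 1/4$, the running time is $n^{2+4c^2+o(1)}$, compared with $n^{2+c}$ previously. An analogous bound holds for coarse correlated equilibria of general-sum games with any fixed number of players. The algorithm uses fast rectangular matrix multiplication in preprocessing only.

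## 1 Introduction

We consider two-player zero-sum games given by an explicit payoff matrix $A\in[-1,1]^{m\times n}$. With $\Delta_n$ denoting the probability simplex in $\mathbb R^n$, the problem is
$$\min_{x\in\Delta_n}\ \max_{y\in\Delta_m}\ y^TAx. \tag{G}$$
Instances of (G) include margin maximization in boosting and linear feasibility problems of bounded width. We seek strategies with primal-dual gap at most $\epsilon$, in the regime where $m$ and $n$ are large compared to $1/\epsilon$. Work on this regime has followed two lines, whose guarantees differ by a polynomial factor in $1/\epsilon$.

**Deterministic methods.** Mirror-prox (Nemirovski, 2004) and smoothing (Nesterov, 2005) solve (G) with $O(\log(mn)/\epsilon)$ products with $A$ and $A^T$. Karmarkar et al. (2025, 2026a) reduced the number of products to $\tilde O(\epsilon^{-2/3})$, which is optimal by Kornowski and Shamir (2025). They left improvements in running time as an open direction. They later obtained such improvements for the related hard-margin classification problem, using randomization (Karmarkar et al., 2026b).

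Interior point methods depend only logarithmically on $1/\epsilon$, but they are superlinear in the input size. With current matrix multiplication exponents, the deterministic solver of van den Brand (2020) takes time $n^{9/4+o(1)}\log(1/\epsilon)$ when $m=n$.

**Randomized methods.** Grigoriadis and Khachiyan (1995) showed that sampling one row and one column per iteration solves (G) in time $\tilde O((m+n)/\epsilon^2)$; see also Clarkson et al. (2012). Variance reduction gives $\tilde O(mn+\sqrt{mn(m+n)}/\epsilon)$ (Carmon et al., 2019). In neither bound does a power of $1/\epsilon$ multiply the input size.

Some advantage for randomization is unavoidable, because a deterministic algorithm must read $\Omega(mn)$ entries whenever $\epsilon<1/2$ (Grigoriadis and Khachiyan, 1995). That bound does not grow with $1/\epsilon$, however. This leaves the question addressed here: *must a deterministic algorithm pay a fixed power of $1/\epsilon$ for each entry of the matrix?*

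**Table 1.** Running times for (G), with $\Lambda=\log(mn)/\epsilon$. The last column is the exponent of $n$ when $m=n$, $\epsilon=n^{-c}$ and $c\le1/4$.

| Algorithm | Deterministic | Running time | Exponent |
|---|---|---|---|
| Grigoriadis and Khachiyan (1995) | no | $\tilde O((m+n)/\epsilon^2)$ | $1+2c$ |
| Carmon et al. (2019) | no | $\tilde O(mn+\sqrt{mn(m+n)}/\epsilon)$ | $2$ |
| Nemirovski (2004), Nesterov (2005) | yes | $O(mn\Lambda)$ | $2+c$ |
| van den Brand (2020), for $m=n$ | yes | $n^{9/4+o(1)}\log(1/\epsilon)$ | $9/4$ |
| Karmarkar et al. (2026a) | yes | $\tilde O(\epsilon^{-2/3})$ products; other work not bounded | $2+2c/3$ for the products alone |
| **TOH (this paper)** | yes | $O(mn\Lambda^\delta)+(m+n)\,\mathrm{poly}(\Lambda)$ | at most $2+4c^2$, and below $2+2c/3$ |

**Our contributions.** We answer the question in the negative. For every fixed $\delta>0$, TOH solves (G) deterministically in time
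$$O\big(mn\Lambda^\delta+(m+n)\Lambda^{C}\big),$$
where $C$ depends only on $\delta$ (Theorem 2). To our knowledge, no deterministic bound of this form was known for any $\delta<1$.

For square games with $\epsilon=n^{-c}$, the excess of the exponent over $2$ drops from linear to quadratic in $c$. TOH improves polynomially on every deterministic entry of Table 1 for all $0<c<1/3$ (Corollary 1). For example, at $\epsilon=n^{-1/10}$ it takes time $n^{2.03+o(1)}$. Mirror-prox takes $n^{2.1}$, and $\epsilon^{-2/3}$ dense products take more than $n^{2.066}$.

The method also computes an $\epsilon$-coarse correlated equilibrium of a game with $N$ players and $n$ actions each. For fixed $N$, the leading term of its running time is $n^N\Lambda^\delta$ (Theorem 3). Optimistic learning with exact expected payoffs takes $\tilde O(n^N/\epsilon)$ (Daskalakis et al., 2021).

**Comparison to lower bounds.** When $\min\{m,n\}\ge\Lambda^C$, our bound is within a factor $O(\Lambda^\delta)$ of the $\Omega(mn)$ lower bound. It is also smaller than the cost of the $\tilde\Omega(\epsilon^{-2/3})$ dense products required by Kornowski and Shamir (2025). There is no conflict, since their algorithms see $A$ only through an oracle. TOH reads the entries and multiplies submatrices of $A$ by their own transposes. Thus the deterministic oracle complexity of (G) does not determine its running time.

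**Our techniques.** As in Grigoriadis and Khachiyan (1995), the players use sparse strategies, against which exact payoffs are cheap to compute. The difficulty is to choose these strategies without random bits and without a pass over $A$ in each iteration. We use two observations.

First, the sparse strategy $\tilde x$ need not approximate the dense iterate $x$ against every row. It suffices for $A(\tilde x-x)$ to be small in mean square under the opponent's current distribution. A row of small weight may receive a large error. But $\tilde x$ is the strategy that is actually played and averaged into the output, so the opponent observes that error exactly and responds to it.

Second, this mean-square error has an upper bound that is cheap to evaluate for every distribution of the opponent. The few rows of large weight are read directly. The remaining rows are dominated by a multiple of the uniform distribution, under which the error is a quadratic form in $A^TA$. We need only the diagonal blocks of $A^TA$, of width $\mathrm{poly}(\Lambda)$. Each block comes from a very thin matrix, so all of them can be computed in almost-linear time.

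Several ingredients are known:

- The outer iteration is optimistic Hedge (Rakhlin and Sridharan, 2013; Syrgkanis et al., 2015), analyzed in local norms as in Daskalakis et al. (2021).
- The greedy rule in our sparsifier is the usual derandomization of Maurey's sampling argument (Pisier, 1981). It is related to oblivious rounding (Young, 1995) and herding (Chen et al., 2010).
- Karmarkar et al. (2025, 2026a) also work with a model of $A$ in local norms, which they learn from oracle calls.
- Inner products of columns, computed by fast matrix multiplication, replace randomness in the algorithmic regularity lemma of Alon et al. (1994). Later deterministic weak regularity algorithms (Fox et al., 2019; Ivan and Vladu, 2026) spend $\mathrm{poly}(1/\epsilon)$ operations per entry, which is the overhead we need to avoid.

## 2 Notation and Preliminaries

We assume $m,n\ge2$ and $\epsilon\in(0,1]$, and write $\Lambda=\log(mn)/\epsilon$. Logarithms are natural, so $\Lambda\ge1/\epsilon\ge1$. Running time counts arithmetic operations, comparisons and evaluations of $\exp$.

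For $R\subseteq[n]$, let $x(R)=\sum_{j\in R}x_j$, and let $x_R$ be $x$ with the coordinates outside $R$ set to zero. The $j$th unit vector is $\mathbf 1_j$, and $\mathrm{softmax}(a)_i=e^{a_i}/\sum_l e^{a_l}$. For $w\in\Delta_m$, define the local seminorm
$$\|u\|_w=\Big(\sum_i w_iu_i^2\Big)^{1/2}.$$
It satisfies $\sum_iw_i|u_i|\le\|u\|_w\le\|u\|_\infty$.

**Primal-dual gap.** For $(x,y)\in\Delta_n\times\Delta_m$, let
$$\mathrm{Gap}(x,y)=\max_i\,(Ax)_i-\min_j\,(A^Ty)_j .$$
A pair with $\mathrm{Gap}(x,y)\le\epsilon$ is an *$\epsilon$-solution* of (G).

**Matrix multiplication.** Let $\omega(1,k,1)$ be the infimum of all $\tau$ such that a $g\times\lceil g^k\rceil$ matrix can be multiplied by a $\lceil g^k\rceil\times g$ matrix in $O(g^\tau)$ operations. This exponent does not change when the three dimensions are permuted (Bürgisser et al., 1997, Chapter 15). We use two known bounds.

**Fact 1** (Lotti and Romani, 1983). $\lim_{k\to\infty}\big(\omega(1,k,1)-k\big)=1$.

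**Fact 2** (Uznański, 2026, Corollary 1.2, extending OpenAI, 2026). For every real $k\ge1/2$, $\ \omega(1,k,1)\le1+k+\frac1{4k}$.

The main bounds of Theorems 2 and 3 need only Fact 1. Fact 2 supplies the explicit exponents.

**Gram blocks.** Given an integer $g\le n$, split $[n]$ into $B=\lceil n/g\rceil\le2n/g$ intervals $J_1,\dots,J_B$ of length at most $g$. Let $A_b$ consist of the columns of $A$ indexed by $J_b$. The *Gram blocks of $A$ of width $g$* are the matrices $G_b=A_b^TA_b$. When $g>n$, no blocks are computed.

## 3 Deterministic Thinning

This section gives the routine that replaces sampling. It takes a strategy $x$ and a distribution $w$ over the rows, and it returns a sparse strategy whose payoffs are close to those of $x$ in $\|\cdot\|_w$. It has two integer parameters $1\le K\le g$. Roughly, $K$ is the factor saved over a full matrix-vector product, and $g$ controls the error.

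---

**Algorithm 1.** $\mathrm{Thin}(A,x,w)$

**Input:** $x\in\Delta_n$, $w\in\Delta_m$, integers $1\le K\le g$, and the Gram blocks of $A$ of width $g$.

1. If $g>n$, return $x$.
2. Let $H=\{i: w_i>K/m\}$. Let $D$ be the diagonal matrix with $D_{ii}=K/m+w_i$ for $i\in H$ and $D_{ii}=K/m$ otherwise. Write $Q=A^TDA$.
3. For $b=1,\dots,B$:
   - (a) Cut $J_b$ into consecutive *runs*. Each run starts at the first unused index and is extended for as long as its $x$-mass stays at most $K/n$. An index of mass greater than $K/n$ forms a run by itself.
   - (b) Set $e=0$.
   - (c) For each run $R$ in order, let $j$ be the first minimizer of $(Qe)_l$ over $l\in R$. Set $\tilde x_R=x(R)\mathbf 1_j$ and $e\leftarrow e+\tilde x_R-x_R$.
4. Return $\tilde x$.

---

The matrix $Q$ is never formed. The vector $e$ holds the error accumulated in the current block, and each run sends its mass to the coordinate least correlated with that error. Squared errors therefore add within a block, as they would in expectation under independent sampling. Across blocks we use only the triangle inequality, which is why the off-diagonal blocks of $A^TA$ are not needed.

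The guarantee is as follows. Its proof is in Appendix A.

**Theorem 1.** *For every $x\in\Delta_n$ and $w\in\Delta_m$, Algorithm 1 returns $\tilde x\in\Delta_n$ with*
$$|\mathrm{supp}(\tilde x)|\le\frac{4n}K+g\qquad\text{and}\qquad\|A(\tilde x-x)\|_w\le\frac{4K}{\sqrt g}.$$
*Given the Gram blocks, both $\tilde x$ and the exact product $A\tilde x$ can be computed in time $O(mn/K+(m+n)g)$.*

**Remark 1.** The Gram blocks depend on neither $x$ nor $w$. One preprocessing step therefore serves any sequence of calls, including adaptively chosen ones.

**Remark 2.** Theorem 1 gives no useful bound on $\|A(\tilde x-x)\|_\infty$. It cannot serve as an approximate oracle inside an arbitrary first-order method. The method of the next section is arranged so that the weighted bound suffices.

## 4 Thinned Optimistic Hedge

Algorithm 2 runs optimistic Hedge for both players. The dense iterates $x_t,y_t$ serve only as inputs to Algorithm 1. The payoff vectors and the output are computed from the thinned strategies.

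---

**Algorithm 2.** Thinned Optimistic Hedge (TOH)

**Input:** $A$, and integers $1\le K\le g$ and $T\ge1$.

1. Compute the Gram blocks of $A$ and of $A^T$ of width $g$.
2. Set $\eta=1/10$, $\ h_0=S_0=0\in\mathbb R^m$, and $h_0'=S_0'=0\in\mathbb R^n$.
3. For $t=1,\dots,T$:
   - (a) $y_t=\mathrm{softmax}(\eta(S_{t-1}+h_{t-1}))$ and $x_t=\mathrm{softmax}(\eta(S'_{t-1}+h'_{t-1}))$.
   - (b) $\tilde x_t=\mathrm{Thin}(A,x_t,y_t)$ and $\tilde y_t=\mathrm{Thin}(A^T,y_t,x_t)$.
   - (c) $h_t=A\tilde x_t$ and $h_t'=-A^T\tilde y_t$.
   - (d) $S_t=S_{t-1}+h_t$ and $S_t'=S_{t-1}'+h_t'$.
4. Return $\bar x=\frac1T\sum_t\tilde x_t$ and $\bar y=\frac1T\sum_t\tilde y_t$.

---

Our main result is the next theorem. Its proof combines a regret bound in local norms with the cost of Step 1, and it appears in Appendix B.

**Theorem 2.** *Let $\zeta=4K/\sqrt g$. Each iteration of Algorithm 2 takes time $O(mn/K+(m+n)g)$, and the output satisfies*
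$$\mathrm{Gap}(\bar x,\bar y)\le\frac{10\log(mn)+1}{T}+2\zeta+5\zeta^2. \tag{1}$$
*In particular, for any $K$, the output is an $\epsilon$-solution when*
$$T=\Big\lceil\frac{20\log(mn)+2}{\epsilon}\Big\rceil,\qquad g=\Big\lceil\Big(\frac{24K}{\epsilon}\Big)^2\Big\rceil. \tag{2}$$
*Moreover, for every fixed $\delta\in(0,1]$ there is a constant $C$ such that, with $K=T$, the total running time is*
$$O\big(mn\Lambda^\delta+(m+n)\Lambda^C\big).$$
*By Fact 2, one can take $C=4/\delta+5$.*

With $K=T$, the entire main loop costs $O(mn+(m+n)\Lambda^5)$, and the factor $\Lambda^\delta$ comes from Step 1 alone. A smaller $K$ moves work from preprocessing to the loop. For square games the tradeoff is explicit.

**Corollary 1.** *Let $m=n$ and $\epsilon=n^{-c}$, and fix $c>0$ and $\kappa\ge0$ with $c+\kappa\le1/2$. With $K=\lceil n^\kappa\rceil$ and the parameters (2), Algorithm 2 finds an $\epsilon$-solution in time $n^{2+\theta+o(1)}$, where*
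$$\theta=\max\big\{(c+\kappa)^2,\ \ c-\kappa,\ \ 3c+2\kappa-1\big\}.$$
*For $c\le1/4$, one can achieve $\theta=4c^2$. For every $c<1/3$, one can achieve $\theta<2c/3$.*

The example in the introduction is $c=0.1$ and $\kappa=0.07$.

Thinning does not rely on the zero-sum property. Consider a game with $N$ players and payoff tables $u_1,\dots,u_N:[n]^N\to[-1,1]$. A distribution $\sigma$ on $[n]^N$ is an *$\epsilon$-coarse correlated equilibrium* if, for every player $i$ and action $a$,
$$\mathbb E_{s\sim\sigma}\,u_i(a,s_{-i})\le\mathbb E_{s\sim\sigma}\,u_i(s)+\epsilon .$$
The following extension is proved in Appendix C.

**Theorem 3.** *Fix $N\ge2$ and $\delta\in(0,1]$, and let $\Lambda=\log(n^N)/\epsilon$. There are a constant $C'$ and a deterministic algorithm that computes an $\epsilon$-coarse correlated equilibrium in time*
$$O\big(n^N\Lambda^\delta+n^{N-1}\Lambda^{C'}\big).$$
*The output is a uniform mixture of $O(\Lambda^2)$ product distributions.*

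## 5 Discussion

We showed that, for dense games with many actions, a deterministic algorithm need not pay any fixed power of $1/\epsilon$ per payoff entry. The result is asymptotic. It relies on rectangular matrix multiplication algorithms with very large constants, and we do not claim a practical speedup.

Three questions remain open:

- Can the factor $\Lambda^\delta$ be replaced by a polylogarithm, or obtained without fast matrix multiplication?
- Can $mn$ be replaced by the number of nonzero entries? Our bound does not improve on mirror-prox for sufficiently sparse matrices.
- Does a similar bound hold when one player's strategy lies in a Euclidean ball? Thinning preserves the $\ell_1$ norm but can greatly increase the $\ell_2$ norm, so our argument does not apply there.

## Appendix A. Omitted Proofs from Section 3

We first bound the error within one block. Write $\|e\|_Q=(e^TQe)^{1/2}$, which is a seminorm because $Q$ is positive semidefinite.

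**Lemma 1.** *Suppose $g\le n$, and let $e_b=(\tilde x-x)_{J_b}$. Then*
$$\|e_b\|_Q^2\le\frac{8K^2}{n}\,x(J_b).$$

*Proof.* Since $|A_{il}|\le1$, we have $Q_{ll}\le\sum_iD_{ii}\le K+1\le2K$ for every $l$. By the triangle inequality, $\|f\|_Q\le\sqrt{2K}\,\|f\|_1$ for every $f\in\mathbb R^n$.

Consider a run $R$ of block $b$ with mass $\mu=x(R)$. Let $e$ be the error before this run, let $j$ be the selected index, and let $f=\mu\mathbf 1_j-x_R$ be the increment of $e$. By the choice of $j$,
$$e^TQf=\sum_{l\in R}x_l\big((Qe)_j-(Qe)_l\big)\le0 .$$

If $|R|=1$, then $f=0$. Otherwise $\mu\le K/n$ and $\|f\|_1\le2\mu$, so $\|f\|_Q^2\le8K\mu^2\le8K^2\mu/n$. In both cases,
$$\|e+f\|_Q^2\le\|e\|_Q^2+\frac{8K^2}{n}\,x(R).$$
The vector $e$ starts at $0$ and ends at $e_b$. Summing over the runs of the block gives the claim. ∎

**Proof of Theorem 1.** If $g>n$, then $\tilde x=x$ has fewer than $g$ nonzero entries, the error is zero, and $A\tilde x$ costs $O(mg)$. From now on assume $g\le n$. Each run keeps its total mass, so $\tilde x\in\Delta_n$.

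*Support.* By the rule in Step 3(a), two consecutive runs of a block have total mass greater than $K/n$. A block with $s$ runs contains $\lfloor s/2\rfloor$ disjoint such pairs. Hence $s\le2n\,x(J_b)/K+1$. Each run contributes at most one nonzero entry, so
$$|\mathrm{supp}(\tilde x)|\le\frac{2n}K+B\le\frac{2n}K+\frac{2n}g\le\frac{4n}K .$$

*Error.* We have $D_{ii}\ge w_i$ for every $i$, whether or not $i\in H$. Thus $\|Af\|_w\le\|f\|_Q$ for all $f$. The triangle inequality, Lemma 1 and the Cauchy–Schwarz inequality give
$$\|A(\tilde x-x)\|_w\le\sum_{b=1}^B\|e_b\|_Q\le\sqrt{\frac{8K^2}n}\,\sum_{b=1}^B\sqrt{x(J_b)}\le\sqrt{\frac{8K^2B}n}\le\frac{4K}{\sqrt g}.$$

*Time.* Finding $H$ takes time $O(m)$, and $|H|\le m/K$ because $w$ sums to one. While processing block $b$, we maintain the numbers $v_i=(Ae)_i$ for $i\in H$. The vector $e$ is supported on $J_b$, so for $l\in J_b$,
$$(Qe)_l=\frac Km\sum_{l'\in J_b}(G_b)_{ll'}\,e_{l'}+\sum_{i\in H}w_iA_{il}v_i .$$
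This costs $O(g+|H|)$ and is evaluated once for each $l\in[n]$. Updating $v$ after a run $R$ costs $O(|R|\,|H|)$. The total time is therefore $O(m+ng+mn/K)$.

Finally, $A\tilde x$ is a combination of at most $4n/K$ columns of $A$, so it costs $O(m+mn/K)$. ∎

## Appendix B. Omitted Proofs from Section 4

Two lemmas precede the proof of Theorem 2. The first is a variant of the local-norm regret bound of Daskalakis et al. (2021), and we include its proof for completeness.

**Lemma 2.** *Let $0<\eta\le1/10$, let $h_0=0$, and let $h_1,\dots,h_T\in[-1,1]^d$ be arbitrary. Put $S_t=\sum_{s\le t}h_s$ and $p_t=\mathrm{softmax}(\eta(S_{t-1}+h_{t-1}))$. Then $p_t\le2p_{t-1}$ coordinatewise for $t\ge2$, and*
$$\max_i\,(S_T)_i-\sum_{t=1}^T\langle p_t,h_t\rangle\le\frac{\log d}\eta+2\eta\sum_{t=1}^T\|h_t-h_{t-1}\|_{p_t}^2-\frac1{4\eta}\sum_{t=2}^T\|p_t-p_{t-1}\|_1^2 .$$

*Proof.* Let $P_t=S_{t-1}+h_{t-1}$. For $t\ge2$, the difference $P_t-P_{t-1}=2h_{t-1}-h_{t-2}$ has entries in $[-3,3]$. Hence $p_t\le e^{6\eta}p_{t-1}\le2p_{t-1}$.

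Define $\Phi(a)=\eta^{-1}\log\sum_ie^{\eta a_i}$ and $\pi(a)=\mathrm{softmax}(\eta a)$. Substituting $\log\pi(a)_i=\eta(a_i-\Phi(a))$ into the definition of relative entropy gives
$$\mathrm{KL}\big(\pi(P_t)\,\|\,\pi(a)\big)=\eta\big(\Phi(a)-\Phi(P_t)-\langle p_t,a-P_t\rangle\big). \tag{3}$$
Let $\alpha_t=\mathrm{KL}(p_t\|\pi(S_t))$ and $\beta_t=\mathrm{KL}(p_t\|\pi(S_{t-1}))$. Subtracting (3) at $a=S_{t-1}$ from (3) at $a=S_t$ yields
$$\alpha_t-\beta_t=\eta\big(\Phi(S_t)-\Phi(S_{t-1})-\langle p_t,h_t\rangle\big).$$
Sum over $t$, and use $\max_i(S_T)_i\le\Phi(S_T)$ and $\Phi(0)=\eta^{-1}\log d$. This gives
$$\max_i\,(S_T)_i-\sum_{t=1}^T\langle p_t,h_t\rangle\le\frac{\log d}\eta+\frac1\eta\sum_{t=1}^T(\alpha_t-\beta_t). \tag{4}$$

To bound $\alpha_t$ from above, let $\xi=h_t-h_{t-1}=S_t-P_t$, so that $|\eta\xi_i|\le1$. We use (3), the inequality $e^z\le1+z+z^2$ for $|z|\le1$, and $\log(1+z)\le z$:
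$$\alpha_t=\log\sum_i(p_t)_i\,e^{\eta\xi_i}-\eta\langle p_t,\xi\rangle\le\eta^2\|h_t-h_{t-1}\|_{p_t}^2. \tag{5}$$

To bound $\beta_t$ from below for $t\ge2$, apply Pinsker's inequality twice:
$$\|p_t-p_{t-1}\|_1^2\le2\|p_t-\pi(S_{t-1})\|_1^2+2\|p_{t-1}-\pi(S_{t-1})\|_1^2\le4\beta_t+4\alpha_{t-1}.$$
Since $\beta_1\ge0$ and $\alpha_T\ge0$, it follows that
$$\sum_{t=1}^T(\alpha_t-\beta_t)\le2\sum_{t=1}^T\alpha_t-\frac14\sum_{t=2}^T\|p_t-p_{t-1}\|_1^2 .$$
Combining this with (4) and (5) proves the lemma. ∎

The second lemma bounds the cost of preprocessing.

**Lemma 3.** *Fix a real $k\ge1$ and $\rho>\omega(1,k,1)-k-1$. The Gram blocks of width $g$ of an $m\times n$ matrix can be computed in time $O(mng^\rho+ng^{k+\rho})$.*

*Proof.* There is nothing to compute if $g>n$. Otherwise there are at most $2n/g$ blocks. Cut each $A_b$ into at most $m/g^k+1$ horizontal slabs, and pad each slab with zeros to size $\lceil g^k\rceil\times g$.

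The matrix $G_b$ is the sum of $M^TM$ over the slabs $M$. Each product, together with its addition to the sum, costs $O(g^{k+1+\rho})$. The total is
$$O\Big(\frac ng\Big(\frac m{g^k}+1\Big)g^{k+1+\rho}\Big)=O(mng^\rho+ng^{k+\rho}).\qquad∎$$

**Proof of Theorem 2.** The cost per iteration follows from Theorem 1, applied to $A$ and to $A^T$. The same theorem gives, for every $t$,
$$\|A(\tilde x_t-x_t)\|_{y_t}\le\zeta,\qquad\|A^T(\tilde y_t-y_t)\|_{x_t}\le\zeta. \tag{6}$$
The thinned strategies lie in their simplices, so $h_t$ and $h_t'$ have entries in $[-1,1]$. Lemma 2 therefore applies to both players. Denote their regrets by
$$\mathcal R=\max_i\,(S_T)_i-\sum_t\langle y_t,h_t\rangle,\qquad\mathcal R'=\max_j\,(S'_T)_j-\sum_t\langle x_t,h'_t\rangle .$$

*Reduction to regret.* Since $S_T=TA\bar x$ and $S_T'=-TA^T\bar y$,
$$T\cdot\mathrm{Gap}(\bar x,\bar y)=\mathcal R+\mathcal R'+\sum_{t=1}^T\big(\langle y_t,h_t\rangle+\langle x_t,h_t'\rangle\big).$$
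Adding and subtracting $y_t^TAx_t$, and then using (6), we find
$$\langle y_t,h_t\rangle+\langle x_t,h_t'\rangle=\langle y_t,A(\tilde x_t-x_t)\rangle-\langle x_t,A^T(\tilde y_t-y_t)\rangle\le2\zeta .$$
Consequently,
$$\mathrm{Gap}(\bar x,\bar y)\le\frac{\mathcal R+\mathcal R'}T+2\zeta. \tag{7}$$

*Bounding the regrets.* For $t\ge2$, write
$$h_t-h_{t-1}=A(\tilde x_t-x_t)+A(x_t-x_{t-1})+A(x_{t-1}-\tilde x_{t-1}).$$
We bound the three terms in $\|\cdot\|_{y_t}$.

- The first is at most $\zeta$, by (6).
- The second is at most $\|A(x_t-x_{t-1})\|_\infty\le\|x_t-x_{t-1}\|_1$.
- The third is at most $\sqrt2\,\zeta$, by (6) at time $t-1$ and the bound $y_t\le2y_{t-1}$.

Since $2(1+\sqrt2)^2<12$, we obtain
$$\|h_t-h_{t-1}\|_{y_t}^2\le2\|x_t-x_{t-1}\|_1^2+12\zeta^2 .$$
By symmetry, $\|h'_t-h'_{t-1}\|_{x_t}^2\le2\|y_t-y_{t-1}\|_1^2+12\zeta^2$. For $t=1$, both squared seminorms are at most $1$.

Let $M_t=\|x_t-x_{t-1}\|_1^2+\|y_t-y_{t-1}\|_1^2$. Adding the two bounds from Lemma 2 gives
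$$\mathcal R+\mathcal R'\le\frac{\log(mn)}\eta+4\eta+48\eta T\zeta^2+\Big(4\eta-\frac1{4\eta}\Big)\sum_{t=2}^TM_t .$$
At $\eta=1/10$, the coefficient of the last sum is negative. Hence $\mathcal R+\mathcal R'\le10\log(mn)+1+5T\zeta^2$, and (7) yields (1).

*Parameters.* Under (2), we have $g\ge K$, and the first term of (1) is at most $\epsilon/2$. Also $\zeta\le\epsilon/6$, so $2\zeta+5\zeta^2\le\epsilon/3+5\epsilon/36<\epsilon/2$. The output is thus an $\epsilon$-solution.

*Running time.* Let $K=T$. Then $T=O(\Lambda)$ and $g=O(\Lambda^4)$, so the main loop costs
$$O\big(T(mn/K+(m+n)g)\big)=O\big(mn+(m+n)\Lambda^5\big).$$
By Fact 1, there is a $k\ge1$ with $\omega(1,k,1)-k-1<\delta/4$. Apply Lemma 3 with $\rho=\delta/4$ to $A$ and to $A^T$. Step 1 then costs $O(mn\Lambda^\delta+(m+n)\Lambda^{4k+\delta})$.

This proves the claim with $C=\max\{5,4k+\delta\}$. By Fact 2, we may take $k=1/\delta+1$, in which case $C\le4/\delta+5$. ∎

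**Proof of Corollary 1.** Let $\gamma=2(c+\kappa)\in(0,1]$. Then (2) gives $g=\Theta(n^\gamma)$ and $T=n^{c+o(1)}$.

Take $k=1/\gamma$, so that $g^k=\Theta(n)$. By Fact 2, Lemma 3 applies with every $\rho>\gamma/4$. Step 1 therefore costs $n^{2+\gamma^2/4+o(1)}=n^{2+(c+\kappa)^2+o(1)}$. The main loop costs
$$O\big(T(n^2/K+ng)\big)=n^{2+c-\kappa+o(1)}+n^{1+3c+2\kappa+o(1)}.$$
This gives the formula for $\theta$.

For $c\le1/4$, take $\kappa=c$. The three terms are $4c^2$, $0$ and $5c-1$. The first is the largest, because $4c^2-5c+1=(1-4c)(1-c)\ge0$.

For $c<1/3$, first take $\kappa=c/3$, so that $c+\kappa<1/2$. The three terms are $16c^2/9$, $2c/3$ and $11c/3-1$. The first and third are strictly below $2c/3$. A sufficiently small increase of $\kappa$ therefore makes all three strictly smaller than $2c/3$. ∎

## Appendix C. Extension to General-Sum Games

We extend each $u_i$ multilinearly to mixed strategies. For each player $r$, let $U^r$ be the $Nn^{N-1}\times n$ matrix whose entry in row $(i,s_{-r})$ and column $a$ is the payoff of player $i$ when player $r$ uses $a$ and the others use $s_{-r}$. The following lemma thins the strategies of all players in turn.

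**Lemma 4.** *Let $\zeta=4K/\sqrt g$, and suppose that the Gram blocks of $U^1,\dots,U^N$ are available. Given $x^1,\dots,x^N\in\Delta_n$, one can compute $\tilde x^1,\dots,\tilde x^N\in\Delta_n$ and the exact payoff vectors $h^i=u_i(\cdot,\tilde x^{-i})$ in time $O(n^N/K+n^{N-1}g)$, such that*
$$|u_i(\tilde x)-\langle x^i,h^i\rangle|\le2N^2\zeta\quad\text{for every } i .$$

*Proof.* For $0\le r\le N$, define the hybrid profile
$$z^r=(\tilde x^1,\dots,\tilde x^r,x^{r+1},\dots,x^N).$$
Let $z^{r,i}$ be $z^r$ with its $i$th component replaced by $x^i$. For a profile $z$, write $z_{-r}$ for the product distribution of its components other than the $r$th.

For $r=1,\dots,N$ in order, set
$$w^r(i,s_{-r})=\frac{z^{r-1}_{-r}(s_{-r})+z^{r-1,i}_{-r}(s_{-r})}{2N},\qquad\tilde x^r=\mathrm{Thin}(U^r,x^r,w^r).$$
The vector $w^r$ is a probability distribution on the rows of $U^r$. It depends only on the input and on $\tilde x^1,\dots,\tilde x^{r-1}$.

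Let $v=U^r(\tilde x^r-x^r)$. The profiles $z^r$ and $z^{r-1}$ differ only in component $r$, so
$$u_i(z^r)-u_i(z^{r-1})=\sum_{s_{-r}}z^{r-1}_{-r}(s_{-r})\,v_{(i,s_{-r})}.$$
For $i\ne r$, the same identity holds with $z^{r,i}$ and $z^{r-1,i}$ in place of $z^r$ and $z^{r-1}$. For $i=r$, we have $z^{r,i}=z^{r-1,i}$. In either case, Theorem 1 gives
$$|u_i(z^r)-u_i(z^{r-1})|+|u_i(z^{r,i})-u_i(z^{r-1,i})|\le2N\sum_{s_{-r}}w^r(i,s_{-r})\,|v_{(i,s_{-r})}|\le2N\|v\|_{w^r}\le2N\zeta .$$
Both sequences of hybrids start at $x$. They end at $z^N=\tilde x$ and $z^{N,i}=(x^i,\tilde x^{-i})$, and $u_i(z^{N,i})=\langle x^i,h^i\rangle$. Summing over $r$ proves the inequality.

Since $N$ is fixed, forming each $w^r$ takes time $O(n^{N-1})$. Each call to Algorithm 1 takes time $O(n^N/K+n^{N-1}g)$. The distribution $\tilde x^{-i}$ is supported on at most $n^{N-2}(4n/K+g)$ profiles, and each of them contributes to $h^i$ at cost $O(n)$. ∎

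**Proof of Theorem 3.** Set
$$\eta=\frac\epsilon{32},\qquad K=T=\Big\lceil\frac{128\log n}{\epsilon^2}\Big\rceil,\qquad g=\Big\lceil\Big(\frac{16N^2K}\epsilon\Big)^2\Big\rceil,$$
so that $2N^2\zeta\le\epsilon/2$. Compute the Gram blocks of $U^1,\dots,U^N$.

In round $t=1,\dots,T$, each player $i$ forms $x_t^i$ from $h_1^i,\dots,h_{t-1}^i$ by the rule of Lemma 2. Lemma 4 then produces $\tilde x_t$ and the vectors $h_t^i\in[-1,1]^n$. The output $\sigma$ is the uniform mixture of the product distributions $\tilde x_1,\dots,\tilde x_T$.

Each squared local seminorm in Lemma 2 is at most $4$. The regret of every player is therefore at most $\eta^{-1}\log n+8\eta T\le\epsilon T/2$. For every player $i$ and action $a$, Lemma 4 now gives
$$\mathbb E_\sigma\,u_i(a,s_{-i})=\frac1T\sum_th_t^i(a)\le\frac1T\sum_t\langle x_t^i,h_t^i\rangle+\frac\epsilon2\le\frac1T\sum_tu_i(\tilde x_t)+\epsilon=\mathbb E_\sigma\,u_i(s)+\epsilon .$$

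For the running time, note that $T=O(\Lambda^2)$ and $g=O(\Lambda^6)$. The rounds cost $O(n^N+n^{N-1}\Lambda^8)$ in total. By Fact 1, choose $k\ge1$ with $\omega(1,k,1)-k-1<\delta/6$. Lemma 3 with $\rho=\delta/6$ bounds the preprocessing time by $O(n^N\Lambda^\delta+n\Lambda^{6k+\delta})$. The theorem follows with $C'=\max\{8,6k+\delta\}$. ∎
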